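\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\alph*)},itemsep=2pt,topsep=4pt}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\DD}{\mathbb D}
\newcommand{\CP}{\mathcal P}
\newcommand{\CB}{\mathcal B}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CQ}{\mathcal Q}
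\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ba}{\mathbf a}
\newcommand{\bA}{\mathbf A}
\newcommand{\bU}{\mathbf U}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\End}{End}

\title{Renormalisation of critical non-linear heat equations\\ with Gaussian initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a solution theory for dissipative systems of the form $\partial_tA=\Delta A+A\,DA+A^3$ started from a small multiple of the Gaussian free field in the critical dimension $d=4$. The amplitude need not vanish with the mollification, and the theory is global in space and time. We show that a single matrix, the running coupling, determines the solution up to an error that is a power of the mollification scale. We deduce triviality for all coercive cubic reaction--diffusion systems, and the existence of non-Gaussian limits for asymptotically free systems. We also exhibit a system whose solutions converge, without renormalisation, to a self-similar non-Gaussian limit that does not depend on the amplitude of the data.
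\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $n\ge3$ and let $E$ be a finite-dimensional Euclidean space. This paper concerns the system
\begin{equation}\label{eq:A}
\partial_tA=\Delta A+B(A,DA)+P(A)\qquad\text{on }(0,\infty)\times\R^n
\end{equation}
for an $E$-valued function $A$. Here $B(x,y)=\sum_{i=1}^nB_i(x,y_i)$ with $B_i\colon E^2\to E$ bilinear, and $P(x)=P(x,x,x)$ with $P\colon E^3\to E$ symmetric and trilinear.

Chevyrev and Mirsajjadi \cite{CM24} showed that, on the torus, every such equation can be started from the Gaussian free field (GFF) of any fractional dimension $d<4$. At $d=4$ the field and the equation are invariant under the same scaling, and no Picard iterate is more regular than the first. It is suggested in \cite{CM24} that a theory for this case must use structural information, such as the sign of the non-linearity. We show that one sign condition is enough.

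\begin{assumption}\label{ass}
There exists $c>0$ such that $\langle x,B(x,y)+P(x)\rangle\le|y|^2-c|x|^4$ for all $x\in E$ and $y\in E^n$.
\end{assumption}

This assumption is in force throughout. It holds if $B=0$ and $\langle x,P(x)\rangle<0$ for $x\ne0$, whether or not $P$ is monotone or a gradient. It also holds for arbitrary $B$ and $P$ once a large enough damping $-\mu|A|^2A$ is added.

Let $X$ be the centred $E$-valued Gaussian field on $\R^n$ with covariance $(-\Delta)^{-(n-2)/2}$. Its covariance function is a multiple of $|x|^{-2}$, so $X$ is the GFF of dimension $d=4$, and for $n=4$ it is the usual massless free field. We fix a family of smooth even mollifiers $\chi$, supported in the unit ball, of integral one, and uniformly bounded in $C^1$. We put $X^\e=\e^{-n}\chi(\cdot/\e)*X$. For a matrix $Z\in\End(E)$, the \emph{bare coupling}, let $A^\e$ be the solution of \eqref{eq:A} constructed in Section~\ref{sec:det} with
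\[
A^\e_0=ZX^\e\;.
\]
The \emph{running coupling} $Z^\e(t)\in\End(E)$ is the mean response to a constant shift of $X$:
\begin{equation}\label{eq:running}
Z^\e(t)e=\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}\E\,A^\e_t(0)[X+se]\;,\qquad e\in E\;.
\end{equation}
At distances much larger than $\sqrt t$, the field $A^\e_t$ looks like $Z^\e(t)X$, see \eqref{eq:far}. With $(e_a)$ an orthonormal basis of $E$ and $\varsigma=|S^{n-1}|/(4(2\pi)^n)$, define the cubic map $\beta\colon\End(E)\to\End(E)$ by
\begin{equation}\label{eq:beta}
\begin{aligned}
\beta(Z)e={}&3\varsigma\sum_aP(Ze_a,Ze_a,Ze)\\
&+\frac{\varsigma}{2n}\sum_{a,i}\Big\{B_i\big(B_i(Ze,Ze_a),Ze_a\big)-B_i\big(Ze_a,B_i(Ze,Ze_a)\big)\Big\}\;.
\end{aligned}
\end{equation}

We say that solutions \emph{converge} if they converge in $L^q(\PP;C^j(K))$ for all $q,j<\infty$ and all compact $K\subset(0,\infty)\times\R^n$. A limit is then a smooth global solution of \eqref{eq:A} and a measurable function of $X$. We write $\|\cdot\|_q$ for the norm of $L^q(\PP)$.

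\begin{theorem}[Renormalisability]\label{thm:main}
There exist $r,\kappa>0$ and $L\ge2$ with the following properties. For $\e\in(0,1]$ let $I_\e=\{1,L^{-2},L^{-4},\dots\}\cap[\e^2,1]$. Call $(Z,\e,\chi)$ \emph{admissible} if $|Z|\le r$ and $|Z^\e(t)|\le r$ for all $t\in I_\e$.
\begin{enumerate}
\item Uniformly over admissible triples, $t\in I_\e$ and $x\in\R^n$,
\begin{gather*}
\sqrt t\,\|A^\e_t(x)-Z^\e(t)\,\mathrm e^{t\Delta}X^\e(x)\|_2\lesssim|Z^\e(t)|^2\;,\\
Z^\e(L^2t)=Z^\e(t)+\log(L^2)\,\beta(Z^\e(t))+O\big(|Z^\e(t)|^5+(\e^2/t)^\kappa|Z^\e(t)|^3\big)\;.
\end{gather*}
\item Uniformly over pairs of admissible triples $(Z,\e,\chi)$ and $(\bar Z,\bar\e,\bar\chi)$, $t\in(0,1]$ and $x\in\R^n$,
\begin{equation}\label{eq:main}
\sqrt t\,\|A^\e_t(x)-\bar A^{\bar\e}_t(x)\|_2\lesssim t^{-\kappa}\big(|Z^\e(1)-\bar Z^{\bar\e}(1)|+(\e\vee\bar\e)^{2\kappa}\big)\;.
\end{equation}
\item Along any admissible sequence with $\e\to0$, the solutions converge if and only if $Z^\e(1)$ converges. The limit depends only on $\lim Z^\e(1)$, and determines it.
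\end{enumerate}
\end{theorem}

The possible limits thus form a finite-dimensional family. What this family contains depends on $\beta$, and the next three theorems describe three different behaviours.

Call $Z_\star\neq0$ \emph{invariant} if $Z\in\R Z_\star$ implies $Z^\e(t)\in\R Z_\star$ for all $\e,t,\chi$. In that case $\beta(Z_\star)=bZ_\star$ for some $b\in\R$ (see Lemma~\ref{lem:formal}). Invariance usually comes from a symmetry. For instance, if $B=0$ and $P(x)=-|x|^2x$, then the identity is invariant and $b=-(\dim E+2)\varsigma$.

\begin{theorem}[Triviality]\label{thm:trivial}
Suppose that $\langle\beta(Z),Z\rangle<0$ for all $Z\ne0$, which is always the case if $B=0$. Then, for every sufficiently small fixed $Z\ne0$ and every $t>0$, as $\e\downarrow0$,
\[
|Z^\e(1)|\asymp|\log\e|^{-1/2}\;,\qquad\|A^\e_t(x)-Z^\e(1)\,\mathrm e^{t\Delta}X(x)\|_2=O(|\log\e|^{-1})\;.
\]
If instead $Z_\star$ is invariant with $b<0$, and $Z=gZ_\star$ for a small fixed $g>0$, then $\sqrt{4|b\log\e|}\,A^\e_t(x)\to Z_\star\mathrm e^{t\Delta}X(x)$ in $L^2(\PP)$.
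\end{theorem}

\begin{theorem}[Asymptotic freedom]\label{thm:AF}
Suppose that $Z_\star$ is invariant with $b>0$. For every sufficiently small $\bar g>0$ there exist $g_\e>0$, with
\[
g_\e^{-2}=4b|\log\e|+O(\log|\log\e|)\;,
\]
such that the solutions started from $g_\e Z_\star X^\e$ satisfy $Z^\e(1)=\bar gZ_\star$ and converge as $\e\downarrow0$. The limit $A$ is not Gaussian, does not depend on $\chi$, and determines $\bar g$. For every Schwartz function $f$,
\[
\sqrt{2b|\log t|}\,\langle A_t,f\rangle\to\langle Z_\star X,f\rangle\qquad\text{in }L^2(\PP)\text{ as }t\downarrow0\;.
\]
\end{theorem}

The condition $b>0$ is compatible with dissipativity. Take $E=\R\times\R^n$, $A=(u,v)$, and
\begin{equation}\label{eq:example}
\begin{aligned}
\partial_tu&=\Delta u+v\cdot\nabla u-\lambda u^3-\mu|v|^2u\;,\\
\partial_tv&=\Delta v+u\nabla u-|v|^2v\;,
\end{aligned}
\end{equation}
with $\lambda>0$ and $\mu\ge1$. Let $Z_\star$ be the projection onto the first component. We check in Section~\ref{sec:proofs} that Assumption~\ref{ass} holds and that $Z_\star$ is invariant with $b=3\varsigma(\frac16-\lambda)$. So Theorem~\ref{thm:trivial} applies for $\lambda>\frac16$ and Theorem~\ref{thm:AF} applies for $\lambda<\frac16$. Just below this threshold no renormalisation is needed at all.

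\begin{theorem}[An interacting fixed point]\label{thm:fixed}
Consider \eqref{eq:example} with $\mu$ sufficiently large and with $\lambda<\frac16$ sufficiently close to $\frac16$, depending on $\mu$. There exist $\hat g,g_*>0$ and a random solution $A^*$ such that the solutions started from $g_\e Z_\star X^\e$ converge to $A^*$ whenever
\[
0<g_\e\le\hat g\qquad\text{and}\qquad g_\e^2|\log\e|\to\infty\;.
\]
In particular, this holds for every fixed $g_\e=g\in(0,\hat g]$ and every $\chi$. The solution $A^*$ is not Gaussian, it has the same law as $\ell A^*_{\ell^2t}(\ell x)$ for every $\ell>0$, and $\langle A^*_t,f\rangle\to g_*\langle Z_\star X,f\rangle$ in $L^2(\PP)$ as $t\downarrow0$ for every Schwartz function $f$.
\end{theorem}

\begin{remark}
The convergence of solutions in Theorems~\ref{thm:main}, \ref{thm:AF} and~\ref{thm:fixed} carries over to the GFF on the torus, see Appendix~\ref{app}.
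\end{remark}

\begin{remark}
Our results require small couplings and do not include lower order terms in \eqref{eq:A}. The restriction $n\ge3$ is the condition for $|x|^{-2}$ to be locally integrable. The Yang--Mills heat flow without damping violates Assumption~\ref{ass}, and we prove nothing about it.
\end{remark}

\subsection{Method of proof}

We study the renormalisation group map $\CR$, which runs the equation from time $1$ to time $L^2$ and then rescales. It acts on functionals of $X$. The central estimate, Theorem~\ref{thm:contraction}, says that $\CR$ is a projection of finite rank plus a map with small Lipschitz constant.

The obstacle is the presence of large fields. At coupling $g$, regions where the rescaled solution is of order one are expected to have density about $\mathrm e^{-C/g^2}$, so they occur at every scale. The difference of two solutions may be concentrated in these regions, where the linearised flow can expand. Discarding them would leave an error in \eqref{eq:main} that does not vanish with $\e$.

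The deterministic part of the proof (Section~\ref{sec:det}) draws three consequences from Assumption~\ref{ass}. The solution depends locally on the data, however large they are. The linearised flow grows at most like a power of $L$. Finally, an isolated large field disperses quickly enough that it barely affects the linearised flow at time $L^2$.

In the probabilistic part (Section~\ref{sec:prob}) we split a perturbation into pieces that depend on $X$ only inside a ball. Conditionally on the field in that ball, the solution outside it is still small, unless the conditional mean of $X$ is huge. So each piece effectively sees at most one isolated large field. The exceptional case is paid for by a weight that decreases under rescaling.

In Section~\ref{sec:proofs} we combine the resulting cone property of $\CR$ with a Picard expansion to fifth order.

\subsection{Related works and motivations}

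\textbf{Subcritical data.} The case $d=3$ was treated in \cite{CC23,CCHS24}, in order to build state spaces for the Yang--Mills measure. The full range $d<4$ is covered in \cite{CM24}, and \cite{CM26} extends it to non-Gaussian data. See also \cite{HLR23} for the Allen--Cahn equation. The reflection symmetry that we use to centre the solution is the one used in \cite{CM24}.

\medskip\noindent
\textbf{Critical and supercritical data.} The works closest to Theorem~\ref{thm:trivial} are \cite{GRZ25,CD25}. They treat scalar reaction--diffusion equations in the plane started from white noise, with the non-linearity attenuated by $|\log\e|^{-1}$, and obtain Gaussian limits whose variance solves an ODE. In \cite{PY26} a Gaussian limit is proved at fixed coupling for the scalar cubic equation with short-range data in dimension at least three. There the non-linearity vanishes under rescaling. These works rely on comparison arguments for scalar equations, which are not available for differences of solutions of \eqref{eq:A}.

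\medskip\noindent
\textbf{Critical SPDEs.} Weak coupling limits of the four-dimensional Anderson model are obtained in \cite{GR26,DS26}. Non-Gaussian limits are known for a few special models, notably the critical stochastic heat flow \cite{CSZ23}. The closest result to Theorem~\ref{thm:AF} is due to Ferdinand \cite{Fer26}, who constructs asymptotically free solutions of the focusing dynamical $\Phi^4_4$ equation on the torus, for a large number of components and up to a small random time. That problem has space-time noise, and neither result implies the other. In \cite{Fer26} large fields are avoided, whereas here they occur and are controlled. To our knowledge, Theorem~\ref{thm:main} is the first result for a general class of critical non-linear heat equations at fixed coupling, and Theorems~\ref{thm:AF} and~\ref{thm:fixed} give the first non-Gaussian limits for this initial value problem that do not come from an exact solution formula.

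\medskip\noindent
\textbf{Renormalisation group.} The map $\CR$ is a random version of the one in \cite{BKL94}, see also \cite{Kup16}. Our weight is modelled on the large field regulators of constructive field theory \cite{GK85,BY90}. The cone argument comes from the theory of inertial manifolds \cite{FST88,Rob93}. The use of superlinear damping to localise solutions goes back at least to \cite{Bre84}, and appears for singular SPDEs in \cite{MW20}. In physics, a multiplicative renormalisation of the initial field appears in \cite{JSS89}, and the mechanism behind Theorem~\ref{thm:fixed} is that of Banks and Zaks \cite{BZ82}.

\subsection{Notations and preliminaries}

\textbf{Analysis.} We write $\CP_t=\mathrm e^{t\Delta}$ and $|\cdot|_q$ for the norm of $L^q(\R^n)$. Open balls are denoted by $\BB(x,R)$ and $\BB_R=\BB(0,R)$, and $\DD=\{1,2,4,\dots\}$. Matrices carry the Hilbert--Schmidt norm. For a function $H$ of time and space we set
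\[
H^\sharp_t=|H_t|+\sqrt t\,|DH_t|\;.
\]
Constants, whether implicit or denoted by $C$, depend on the equation only through $n$, $\dim E$, $c$ and upper bounds on $B$ and $P$. They are uniform over the family of mollifiers.

\medskip\noindent
\textbf{Probability.} Random variables are functions $V=V[X]$ of the field. Each $V$ generates the stationary field $V(x)=V[X(x+\cdot)]$. The law of $X$ is invariant under $S_\ell X=\ell X(\ell\,\cdot)$ and under $X\mapsto-X(-\,\cdot)$. We call $V$ \emph{odd} if it changes sign under the latter map. Odd integrable variables are centred.

For an open set $O$, let $\CF_O$ be the $\sigma$-algebra generated by $X|_O$. We abbreviate $\CF_R=\CF_{\BB_R}$ and $\E_R=\E[\,\cdot\,|\,\CF_R]$. We freely use hypercontractivity and the theorems of Cameron--Martin, Fernique and Feldman--H\'ajek \cite{Bog98,Jan97}.

\section{Deterministic estimates}\label{sec:det}

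\begin{lemma}\label{lem:apriori}
For $a\in L^\infty$, equation \eqref{eq:A} has a unique global mild solution $A_t=\CS_ta$ with $A_0=a$ and $A^\sharp$ bounded. It is smooth for $t>0$, the function $t\mapsto|A_t|_\infty$ is non-increasing, and
\begin{equation}\label{eq:apriori}
|A_t|_\infty^2\le(|a|_\infty^{-2}+2ct)^{-1}\;,\qquad|A_t|^2\le\CP_t|a|^2\;,\qquad|D^jA_t|_\infty\lesssim_jt^{-j/2}|A_{t/2}|_\infty\;.
\end{equation}
\end{lemma}

\begin{proof}
The usual fixed point argument in the norm $\sup_t|A^\sharp_t|_\infty$ gives a unique solution up to a time of order $|a|_\infty^{-2}$. On this interval $t^{j/2}|D^jA_t|_\infty\lesssim_j|a|_\infty$, and $|A_t-\CP_ta|_\infty\to0$ as $t\downarrow0$. Assumption~\ref{ass} gives $(\partial_t-\Delta)|A|^2\le-2c|A|^4$. The maximum principle yields monotonicity and the first two bounds, hence global existence. For the third bound, restart the equation at time $(1-\tau)t$ with $\tau$ a small constant. By the first bound, the local theory then reaches time $t$.
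\end{proof}

Given a pair $\ba=(a,\bar a)$ of bounded data with solutions $\bA=(A,\bar A)$, define
\[
\CN_\bA H=B(A,DH)+B(H,D\bar A)+P(A,A,H)+P(A,\bar A,H)+P(\bar A,\bar A,H)\;.
\]
Let $H_t=\Gamma^\ba_th$ be the mild solution of $\partial_tH=\Delta H+\CN_\bA H$ with $H_0=h$. Then
\begin{equation}\label{eq:difference}
A_t-\bar A_t=\Gamma^\ba_t(a-\bar a)\;.
\end{equation}

\begin{lemma}\label{lem:linear}
Let $\alpha(s)=|A_s|_\infty+|\bar A_s|_\infty$. Let $t>0$ and $w(x)=\mathrm e^{-\theta|x-x_0|}$ with $0\le\theta\le2t^{-1/2}$. For $1\le q\le q'\le\infty$, the function $H=\Gamma^\ba h$ satisfies
\[
|wH^\sharp_t|_{q'}\lesssim t^{-\frac n2(\frac1q-\frac1{q'})}J_t\,|wh|_q\;,\qquad J_t=\exp\Big(C\int_0^t\frac{\alpha(s)}{\sqrt s}\dd s\Big)\;,
\]
with constants independent of $\ba$.
\end{lemma}

\begin{proof}
By \eqref{eq:apriori}, $|(\CN_\bA H)_u|\lesssim u^{-1/2}\alpha(u/2)H_u^\sharp$ and $\alpha(u/2)\lesssim u^{-1/2}$. Up to time $t$, the heat semigroup obeys its usual estimates in the spaces weighted by $w$. Put $\phi(s)=\sup_{u\le s}|wH_u^\sharp|_q$, which is finite by Picard iteration. For $s\le t$, Duhamel's formula gives
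\[
|wH_s^\sharp|_q\lesssim|wh|_q+\int_0^s\Big(\frac s{s-u}\Big)^{1/2}\frac{\alpha(u/2)}{\sqrt u}\,\phi(u)\dd u\;.
\]
The part of the integral with $u\ge(1-\tau)s$ is $O(\sqrt\tau\,\phi(s))$, and can be absorbed if $\tau$ is a small constant. Gr\"onwall's lemma proves the case $q=q'$.

If $\frac1q-\frac1{q'}\le\frac1{n+1}$, Duhamel's formula on $[s/2,s]$ gives
\[
|wH_s^\sharp|_{q'}\lesssim s^{-\frac n2(\frac1q-\frac1{q'})}\sup_{s/2\le u\le s}|wH_u^\sharp|_q\;.
\]
Applying this $n+1$ times proves the general case.
\end{proof}

\begin{lemma}[Locality]\label{lem:local}
If $a,\bar a\in L^\infty$ agree on $\BB(x,R)$, then, uniformly in $a$ and $\bar a$,
\[
|A_t(x)-\bar A_t(x)|\lesssim t^{-1/2}\mathrm e^{-R/(16\sqrt t)}\;.
\]
\end{lemma}

\begin{proof}
By translation, scaling and \eqref{eq:apriori}, we may take $x=0$, $t=1$ and $R\ge1$. Let $r_j=\frac R8\sum_{0\le i<j}2^{-i/2}<R/2$ and $m_j=\sup_{|y|\le r_j}|(A-\bar A)_{4^{-j}}(y)|$. Apply Lemma~\ref{lem:linear} between the times $4^{-j-1}$ and $4^{-j}$, with $q=\infty$ and $\theta=2^j$. On this interval $\alpha\lesssim2^j$, so $J\lesssim1$ and
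\[
m_j\le C_1m_{j+1}+C_12^j\mathrm e^{-R2^{j/2}/8}
\]
with $C_1$ independent of the data. Applied from time $0$, the same lemma gives $m_j\le C(a,\bar a)\mathrm e^{-R2^j/2}$, so $C_1^jm_j\to0$. Hence $m_0\le C_1\sum_j(2C_1)^j\mathrm e^{-R2^{j/2}/8}\lesssim\mathrm e^{-R/16}$.
\end{proof}

For locally bounded $a$ we can therefore define $\CS_ta=\lim_{R\to\infty}\CS_t(\one_{\BB_R}a)$. This is a smooth solution of \eqref{eq:A} with $|\CS_ta|\le(2ct)^{-1/2}$. It satisfies Lemma~\ref{lem:local} and the semigroup property, and it attains continuous data locally uniformly. We set $A^\e_t=\CS_t(ZX^\e)$.

Let $M=\max\{1,(2c)^{-1/2}\}$. For jointly stationary random solutions we may take expectations in Lemma~\ref{lem:linear} with $q=q'<\infty$. Using \eqref{eq:apriori} to bound $J$, we obtain
\begin{align}
\|A_t(0)-\bar A_t(0)\|_2&\lesssim(t/s)^C\|A_s(0)-\bar A_s(0)\|_2&&\text{for }0<s\le t\;,\label{eq:stat1}\\
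\|A_t^\sharp(0)\|_q&\lesssim(1+t)^C\|a(0)\|_q&&\text{if }|a|\le M\;.\label{eq:stat2}
\end{align}

For $L\ge2$ we now write
\[
T=L^2-1\;,\qquad\omega(x)=\mathrm e^{-|x|/L}\;,\qquad\Gamma_\ba h=(\Gamma^\ba_Th)(0)\;.
\]
In particular $\Gamma_0h=\CP_Th(0)$.

\begin{proposition}\label{prop:Gamma}
There exists an integer $p\ge n$ such that, uniformly in $L\ge2$ and in pairs $\ba,\ba'$ of data bounded by $M$,
\begin{enumerate}
\item $|\Gamma_\ba h|\lesssim L^p|\omega^2h|_2$;
\item $|(\Gamma_\ba-\Gamma_{\ba'})h|\lesssim L^p|\omega(\ba-\ba')|_2\,|\omega h|_2$;
\item $|(\Gamma_\ba-\Gamma_0)h|\lesssim\ell^pL^{-n}|\omega h|_2$ if $\ba$ vanishes outside some ball of radius $\ell\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\alpha(s)\le2M(1+s)^{-1/2}$, we have $J_T\lesssim L^C$. So (a) follows from Lemma~\ref{lem:linear}.

For (b), let $H'=\Gamma^{\ba'}h$ and $f=(\CN_\bA-\CN_{\bA'})H'$. Then
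\[
(\Gamma_\ba-\Gamma_{\ba'})h=\int_0^T(\Gamma^{\bA_s}_{T-s}f_s)(0)\dd s\;,\qquad|f_s|\lesssim s^{-1/2}(\bA-\bA')^\sharp_s\,(H')^\sharp_s\;.
\]
By \eqref{eq:difference} and Lemma~\ref{lem:linear}, $|\omega^2f_s|_q\lesssim L^Cs^{-1/2}|\omega(\ba-\ba')|_2|\omega h|_2$, with $q=1$ for $s\le T/2$ and with $q=\infty$ for $s\ge T/2$. One more application of Lemma~\ref{lem:linear}, from $L^q$ to $L^\infty$, proves (b).

In case (c), \eqref{eq:apriori} gives $\alpha(s)\lesssim\min\{(1+s)^{-1/2},\ell^{n/2}s^{-n/4}\}$. Split the integral defining $J_t$ at $s=\ell^{2n/(n-2)}$. As $n>2$, we find that $J_t\lesssim\ell^C$ for all $t$. Since $A=\Gamma^{(a,0)}a$, and likewise for $\bar A$, Lemma~\ref{lem:linear} with $w=1$ gives
\[
|\bA^\sharp_s|_2\lesssim\ell^C(1+s)^{-n/4}\;,\qquad|\bA^\sharp_s|_\infty\lesssim\ell^Cs^{-n/2}\;.
\]
Let $H=\Gamma^\ba h$. Then $(\Gamma_\ba-\Gamma_0)h=\int_0^T\CP_{T-s}(\CN_\bA H)_s(0)\dd s$ and $|(\CN_\bA H)_s|\lesssim s^{-1/2}\bA^\sharp_sH^\sharp_s$. We estimate $\omega\,\CN_\bA H$ in $L^1$ for $s\le T/2$ and in $L^\infty$ for $s\ge T/2$. This yields
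\[
|(\Gamma_\ba-\Gamma_0)h|\lesssim\ell^C\Big(L^{-n}\int_0^\infty s^{-1/2}(1+s)^{-n/4}\dd s+L^{1-3n/2}\Big)|\omega h|_2\lesssim\ell^CL^{-n}|\omega h|_2\;.\qedhere
\]
\end{proof}

\section{Probabilistic estimates}\label{sec:prob}

The main results of this section are Theorem~\ref{thm:contraction}, which compares two solutions, and Proposition~\ref{prop:flow}, which follows a single one.

\subsection{Local functionals of the free field}

Let $\CH=\dot H^{(n-2)/2}(\R^n,E)$ be the Cameron--Martin space of $X$. For $h\in\CH$ let $I(h)$ be the Wiener integral, so that $\E[I(h)X]=h$. If $h$ vanishes on an open set $O$, then $I(h)$ is independent of $\CF_O$. By scaling,
\begin{equation}\label{eq:CMnorm}
|u|_\CH\lesssim\max_{j\le n}R^{1+j}|D^ju|_\infty\qquad\text{if $u$ is supported in a ball of radius $R$}\;.
\end{equation}
Fix $\varphi\in C_c^\infty(\BB_{3/2})$ equal to $1$ on $\BB_1$, and put $\varphi_R=\varphi(\cdot/R)$.

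Let $f$ be a test function supported in $\BB(y,R)$ and let $u$ be smooth. Multiplying $u$ by $\varphi_R(\cdot-y)$ and using \eqref{eq:CMnorm}, we get
\begin{equation}\label{eq:dual}
|\langle u,f\rangle|\lesssim\|\langle X,f\rangle\|_2\,\max_{j\le n}R^{1+j}\sup_{\BB(y,3R/2)}|D^ju|\;.
\end{equation}
Taking for $u$ a derivative of the covariance function gives
\begin{equation}\label{eq:cov}
\big|D^j\E[X(x)\langle X,f\rangle]\big|\lesssim_jR\,|x-y|^{-2-j}\|\langle X,f\rangle\|_2\qquad\text{for }|x-y|\ge7R/4\;.
\end{equation}
For $\BB=\BB(y,R)$ let $h_\BB=\E[X\,|\,\CF_\BB]$. By duality, \eqref{eq:cov} says that $\|D^jh_\BB(x)\|_2\lesssim_jR|x-y|^{-2-j}$. In particular $h_\BB$ is smooth for $|x-y|>7R/4$. We measure its size by
\[
\fm_\BB=\sup_{|x-y|\ge2R}\,\max_{j\le n}R^{-1/2}|x-y|^{3/2+j}|D^jh_\BB(x)|\;,\qquad\fm_R=\fm_{\BB_R}\;.
\]
Note that $\fm_R\circ S_\ell=\fm_{\ell R}$.

\begin{lemma}\label{lem:cond}
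Let $\BB=\BB(y,R)$.
\begin{enumerate}
\item The law of $\fm_\BB$ does not depend on $\BB$ and has Gaussian tails.
\item If $\BB'\supset\BB$ is a ball of radius $R'$, then $\fm_{\BB'}\le\fn+C(R/R')^{1/2}\fm_\BB$, where $\fn$ is independent of $\CF_\BB$ and has Gaussian tails, uniformly in $\BB$ and $\BB'$.
\item If $G\ge0$ depends only on the restriction of $X$ to $\{|x-y|>3R\}$, then
\[
\E[G\,|\,\CF_\BB]\lesssim\exp(C\fm_\BB^2)\,\|G\|_2\;.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By invariance we may take $\BB=\BB_1$. By Sobolev embedding, the annulus $|x|\asymp2^i$ contributes $O(2^{-i/2})$ to $\E\fm_\BB$. So $\fm_\BB$ is an almost surely finite seminorm of a Gaussian field, and Fernique's theorem applies.

(b) Let $y'$ be the centre of $\BB'$. If $|x-y'|\ge2R'$, then $|x-y|\ge\max\{2R,|x-y'|/2\}$. So the seminorm that defines $\fm_{\BB'}$, evaluated at $h_\BB$, is at most $C(R/R')^{1/2}\fm_\BB$. Let $\fn$ be the same seminorm evaluated at $h_{\BB'}-h_\BB$. This difference is independent of $\CF_\BB$, and $\fn\le\fm_{\BB'}+C\fm_\BB$.

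(c) This is an inequality of the type introduced in \cite{Wan97}. The field $X^0=X-h_\BB$ is independent of $\CF_\BB$, so $\E[G\,|\,\CF_\BB]=\psi(h_\BB)$ with $\psi(h)=\E G[X^0+h]$. Let $h,h'$ be two realisations of $h_\BB$, with seminorms $m,m'$. Let $\vartheta$ be a cutoff at scale $R$ which vanishes on $\BB(y,2R)$ and equals $1$ outside $\BB(y,3R)$. Set $k=\vartheta(h-h')$. Applying \eqref{eq:CMnorm} on dyadic annuli gives $|k|_\CH\lesssim m+m'$. As $k$ vanishes on $\BB$, it belongs to the Cameron--Martin space of $X^0$, with the same norm. By the Cameron--Martin formula and Cauchy--Schwarz,
\[
\psi(h)^2=\big(\E G[X^0+h'+k]\big)^2\le\exp(|k|_\CH^2)\,\E\big(G[X^0+h']^2\big)\;.
\]
Now integrate $h'$ against the law of $h_\BB$, over the event that $m'$ is at most its median.
\end{proof}

For an $E$-valued $V\in L^2(\CF_R)$, define $\zeta(V)\in\End(E)$ by
\[
\zeta(V)e=\E[V\,I(\varphi_Re)]=\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}\E V[X+se]\;.
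\]
The first expression shows that $\zeta(V)$ depends only on the first chaos component of $V$ and that $|\zeta(V)|\lesssim R\|V\|_2$. The second shows that $\zeta(V)$ does not depend on $R$, and that
\begin{equation}\label{eq:zeta_inv}
\zeta(V(x))=\zeta(V)=\zeta(\ell\,V\circ S_\ell^{-1})\;.
\end{equation}
The next lemma is a quantitative form of the classical fact that, under long-range dependence, the lowest chaos dominates large-scale averages \cite{DM79}.

\begin{lemma}\label{lem:average}
Let $R,\ell\ge1$ and $V\in L^2(\CF_R)$. Write $f^\ell=\ell^{-n}f(\cdot/\ell)$. Uniformly over $f$ in bounded sets of Schwartz functions,
\[
\ell\,\big\|\langle V(\cdot)-\E V-\zeta(V)X,f^\ell\rangle\big\|_2\lesssim R^2\ell^{-1/4}\|V\|_2\;.
\]
\end{lemma}

\begin{proof}
The left-hand side is always $O((\ell+R)\|V\|_2)$, so we may assume that $R\le\ell$. Write $V=\E V+V'+V''$, with $V'$ in the first chaos and $V''$ in the higher ones. Both are $\CF_R$-measurable.

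By density we may suppose that $V'=\int k(x)X(x)\dd x$ for a matrix-valued test function $k$ supported in $\BB_R$. Then $\zeta(V)=\hat k(0)$, and \eqref{eq:dual} gives $|\hat k(\xi)-\hat k(0)|\lesssim R^2|\xi|(1+R|\xi|)^n\|V\|_2$. The spectral density of $X$ is $|\xi|^{2-n}$, so
\[
\|\langle V'(\cdot)-\zeta(V)X,f^\ell\rangle\|_2\lesssim R^2\ell^{-2}\|V\|_2\;.
\]

For $|x|\ge4R$, \eqref{eq:dual} and \eqref{eq:cov} show that the product of the orthogonal projections onto the Gaussian spaces of $\BB_R$ and $\BB(x,R)$ has norm $\varrho\lesssim R^2|x|^{-2}$. Conditional expectations are the second quantisations of these projections \cite[Ch.~4]{Jan97}, so their product has norm at most $\varrho^j$ on the $j$-th chaos. Therefore
\[
|\E\langle V''(0),V''(x)\rangle|\lesssim\min\{1,R^4|x|^{-4}\}\,\|V\|_2^2\le(R/|x|)^{5/2}\|V\|_2^2\;.
\]
As $\frac52<n$, this gives $\|\langle V''(\cdot),f^\ell\rangle\|_2\lesssim(R/\ell)^{5/4}\|V\|_2$.
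\end{proof}

\begin{definition}
For $N\ge1$, let $\CB_N$ be the Banach space of $E$-valued random variables with finite norm
\[
\|V\|_{\CB_N}=\inf\Big\{\sum_{R\in\DD}R^N\|(1+\fm_R)^NV_R\|_2\;:\;V=\sum_{R\in\DD}V_R\,,\ V_R\in L^2(\CF_R)\Big\}\;.
\]
We also use the unweighted norms $[V]_{q,N}=\|V\|_q+\sum_{R\in\DD}R^N\|V-\E_RV\|_q$.
\end{definition}

Let $d_1=\E_1$ and $d_R=\E_R-\E_{R/2}$ for $R\in\DD\setminus\{1\}$. Note that $\|V-\E_RV\|_q\le2\|V-V'\|_q$ for every $\CF_R$-measurable $V'$. Together with the decomposition $V=\sum_Rd_RV$ and H\"older's inequality, this gives
\begin{gather}
[V]_{2,N}\lesssim\|V\|_{\CB_N}\lesssim[V]_{4,N}\;,\label{eq:equiv}\\
[V(x)]_{q,N}\lesssim(1+|x|)^N[V]_{q,N}\;,\qquad[V\otimes V']_{q,N}\lesssim[V]_{2q,N}[V']_{2q,N}\;.\label{eq:algebra}
\end{gather}
The formula $\zeta(V)=\sum_R\zeta(d_RV)$ extends $\zeta$, with $|\zeta(V)|\lesssim[V]_{2,1}$, and \eqref{eq:zeta_inv} remains true.

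We will need two interpolation bounds. Suppose that $\|V\|_4\lesssim1$ and $\|V-\E_RV\|_4\lesssim R^{-N-1}$. Since also $\|V-\E_RV\|_q\le2\|V\|_q$, summing the smaller of the two bounds over $R$ gives
\begin{equation}\label{eq:interp}
\|V\|_{\CB_N}\lesssim\|V\|_4^{1/(N+1)}\;,\qquad|\zeta(V)|\lesssim\|V\|_2^{N/(N+1)}\;.
\end{equation}

Finally, let $\Psi=\CP_1X(0)$. Then $\|\Psi-\E_R\Psi\|_q\lesssim\mathrm e^{-R}$ and $\zeta(Z\Psi)=Z$. Hence
\[
\Pi V=\zeta(V)\Psi
\]
is a bounded projection of finite rank on $\CB_N$.

\subsection{The renormalisation group map}

For $L\in\DD\setminus\{1\}$ and $T=L^2-1$, define
\[
\CR U=L\,\big(\CS_TU(\cdot)\big)(0)\circ S_L^{-1}\;,\qquad\CL V=L\,\big(\CP_TV(\cdot)\big)(0)\circ S_L^{-1}\;.
\]
Both maps preserve oddness, since \eqref{eq:A} is invariant under $A\mapsto-A(-\,\cdot)$. Moreover $\CL\Psi=\Psi$ and $\zeta\circ\CL=\zeta$.

Put $U^\e=A^\e_1(0)$. This variable is odd because $\chi$ is even. For $\e\le1$, Lemma~\ref{lem:local} approximates it by $\CF_R$-measurable functions up to $O(\mathrm e^{-R/16})$, uniformly in $X$ and $Z$. In particular, $\zeta(U^\e)$ is still given by the derivative in \eqref{eq:running}. By scaling, for $t\ge\e^2$,
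\begin{equation}\label{eq:scaling}
\sqrt t\,A^\e_t(0)=U^{\e/\sqrt t}\circ S_{\sqrt t}\;,\qquad Z^\e(t)=\zeta(U^{\e/\sqrt t})\;,\qquad\CR U^\e=U^{\e/L}\;.
\end{equation}
Applying Lemma~\ref{lem:average} with $\ell=t^{-1/2}$ to each $d_RU^{\e/\sqrt t}$ and summing, we obtain
\begin{equation}\label{eq:far}
\|\langle A^\e_t-Z^\e(t)X,f\rangle\|_2\lesssim_ft^{1/8}\qquad\text{for }\e^2\le t\le1\;.
\end{equation}

Let $\CK_N$ be the set of odd $U$ such that, almost surely,
\[
|U|\le M\qquad\text{and}\qquad|U-\E_RU|\le M_NR^{-N-1}\quad\text{for every }R\ge1\;.
\]
Here $M_N\ge2$ is fixed so that $U^\e\in\CK_N$ for all $Z$ and all $\e\le1$. By \eqref{eq:equiv}, the set $\CK_N$ is bounded in $\CB_N$.

\begin{theorem}\label{thm:contraction}
Let $N\ge100p^2$, with $p$ as in Proposition~\ref{prop:Gamma}. For every sufficiently large $L\in\DD$ there exists $r_0>0$ such that
\[
\|\CR U-\CR\bar U-\Pi(U-\bar U)\|_{\CB_N}\le L^{-1/9}\|U-\bar U\|_{\CB_N}
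\]
for all $U,\bar U\in\CK_N$ with $\|U\|_2,\|\bar U\|_2\le r_0$. Moreover $\|\CL V-\Pi V\|_{\CB_N}\le L^{-1/9}\|V\|_{\CB_N}$ for all centred $V\in\CB_N$.
\end{theorem}

\begin{proof}
In this proof constants may depend on $N$, but not on $L$ or $R$. Let $\bU=(U,\bar U)$ and $\ba=\bU(\cdot)$. Write $\|Y\|'=\|Y\circ S_L^{-1}\|_{\CB_N}$. Thus
\[
\|Y\|_2\le\|Y\|'\le\rho^N\|(1+\fm_{\rho L})^NY\|_2\qquad\text{if $Y$ is $\CF_{\rho L}$-measurable and $\rho\in\DD$}\;.
\]
Let $R\in\DD$ and let $V$ be $\CF_R$-measurable with $\|(1+\fm_R)^NV\|_2=1$. Set
\[
Y=L\,\Gamma_\ba V(\cdot)\;,\qquad G=L\,\E V+\zeta(V)\,\Psi\circ S_L\;.
\]
We will show that
\begin{equation}\label{eq:atom}
\|Y-G\|'\lesssim R^N(\log L)^{3N}L^{-1/8}\;.
\end{equation}
Both $Y$ and $G$ are linear in $V$ and continuous from $\CB_N$ to $L^2(\PP)$. So \eqref{eq:atom} can be summed over a decomposition of any element of $\CB_N$. For the centred element $U-\bar U$, this gives the first claim by \eqref{eq:difference}. The choice $\bU=0$ gives the second.

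Put $\delta=1/(16p)$, so that $\delta N\ge6p$.

\medskip\noindent\emph{Step 1: localisation.} Let $\rho_0$ be the least element of $\DD$ with $\rho_0\ge\max\{(\log L)^2,2R/L\}$. For dyadic $\rho\ge\rho_0$, define
\[
\ba_\rho=\one_{\BB_{\rho L/2}}(\E_{\rho L/2}\bU)(\cdot)\;,\qquad Y_\rho=L\,\Gamma_{\ba_\rho}\big(\one_{\BB_{\rho L/2}}V(\cdot)\big)\;.
\]
Both are $\CF_{\rho L}$-measurable. By the definition of $\CK_N$,
\begin{equation}\label{eq:arho}
|\omega(\ba-\ba_\rho)|_2\lesssim L^{n/2}\eta_\rho\;,\qquad\eta_\rho=\mathrm e^{-\rho/4}+(\rho L)^{-N-1}\;.
\end{equation}
Parts (a) and (b) of Proposition~\ref{prop:Gamma} show that $Y_\rho\to Y$ in $L^2(\PP)$, and that
\begin{equation}\label{eq:Yrho}
|Y_\rho|\lesssim L^{2p}|\one_{\BB_{\rho L/2}}\omega V(\cdot)|_2\;,\qquad|Y_{2\rho}-Y_\rho|\lesssim L^{2p}\eta_\rho|\one_{\BB_{\rho L}}\omega V(\cdot)|_2\;.
\end{equation}
By Lemma~\ref{lem:cond}(b), $\|(1+\fm_{R'})^NV(x)\|_2\lesssim1$ whenever $\BB(x,R)\subset\BB_{R'}$. Since $|\omega|_2\lesssim L^p$, we obtain
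\begin{equation}\label{eq:step1}
\|Y_{\rho_0}\|'\lesssim\rho_0^NL^{3p}\;,\qquad\|Y-Y_{\rho_0}\|'\lesssim L^{3p}\sum_{\rho\ge\rho_0}\rho^N\eta_\rho\lesssim L^{-1}\;.
\end{equation}

\medskip\noindent\emph{Step 2: large balls.} Suppose that $R\ge L^\delta$. Then $\rho_0\lesssim RL^{-\delta}(\log L)^2$, so \eqref{eq:step1} gives $\|Y\|'\lesssim R^NL^{-1}$. Also $\|G\|'\lesssim L+R\lesssim R^NL^{-1}$. This proves \eqref{eq:atom} in this case. From now on $R<L^\delta$, and so $\rho_0\asymp(\log L)^2$.

\medskip\noindent\emph{Step 3: the bound in $L^2(\PP)$.} Let $\Xi$ be the supremum of $|(\Gamma_\ba-\Gamma_0)h|$ over $|\omega h|_2\le1$. Then
\begin{equation}\label{eq:CS}
\|(\Gamma_\ba-\Gamma_0)V(\cdot)\|_2^2\le\int\omega(x)^2\,\E\big[\Xi^2|V(x)|^2\big]\dd x\;.
\end{equation}
Fix $x$, and put $\BB=\BB(x,R)$ and $\ell=6L^\delta$. Compare $\ba$ with $\one_{\BB(x,\ell)}\ba$ by Proposition~\ref{prop:Gamma}(b), and the latter with $0$ by Proposition~\ref{prop:Gamma}(c). Since $\ba$ is bounded,
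\[
\Xi^2\lesssim L^{1/8-2n}+L^{2p}\int_{|z-x|\ge\ell}\omega(z)^2|\ba(z)|\dd z\;.
\]
For $|z-x|\ge\ell$, the variable $(\E_{L^\delta}\bU)(z)$ depends only on the field at distance greater than $3R$ from $x$. It differs from $\ba(z)$ by $O(L^{-\delta N})$. Lemma~\ref{lem:cond}(c) therefore gives
\[
\E\big[|\ba(z)|\,\big|\,\CF_\BB\big]\lesssim\exp(C\fm_\BB^2)\,r_0+L^{-\delta N}\;.
\]
Choose $r_0=\exp(-CL^2)L^{-\delta N}$. On the event $\{\fm_\BB\le L\}$ we then have $\E[\Xi^2\,|\,\CF_\BB]\lesssim L^{1/8-2n}$. On its complement, Proposition~\ref{prop:Gamma}(a) gives $\Xi^2\lesssim L^{2p}\le L^{-2n}\fm_\BB^{2N}$.

As $V(x)$ is $\CF_\BB$-measurable, the normalisation of $V$ yields $\E[\Xi^2|V(x)|^2]\lesssim L^{1/8-2n}$. By \eqref{eq:CS} and $n\ge3$,
\[
\|Y-L\,\Gamma_0V(\cdot)\|_2\lesssim L^{1+1/16-n/2}\le L^{-1/8}\;.
\]
Next apply Lemma~\ref{lem:average} at scale $L$, with $f$ the heat kernel at time $1-L^{-2}$. Since $\|L\CP_TX(0)-\Psi\circ S_L\|_2\lesssim L^{-2}$, it gives $\|L\,\Gamma_0V(\cdot)-G\|_2\lesssim R^2L^{-1/4}\le L^{-1/8}$. Hence
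\begin{equation}\label{eq:step3}
\|Y-G\|_2\lesssim L^{-1/8}\;.
\end{equation}

\medskip\noindent\emph{Step 4: recovering the weight.} Let $\fm=\fm_{\rho_0L}$ and $G_0=\E_{\rho_0L}G$. The exponential tails of $\Psi-\E_\rho\Psi$ give $\|G-G_0\|'\lesssim L^{-1}$. In view of \eqref{eq:step1}, it remains to show that
\[
\|(1+\fm)^N(Y_{\rho_0}-G_0)\|_2\lesssim(\log L)^NL^{-1/8}\;.
\]
The contribution of $\{\fm\le\log L\}$ satisfies this bound by \eqref{eq:step1} and \eqref{eq:step3}. On $\{\fm>\log L\}$, the term $G_0$ contributes $O(L^{-1})$, because $\|G_0\|_4\lesssim L$ and $\fm$ has Gaussian tails.

For the term $Y_{\rho_0}$, let $|x|<\rho_0L/2$ and $\BB=\BB(x,R)$. Lemma~\ref{lem:cond}(b) gives $\fm\le\fn+CL^{-1/4}\fm_\BB$. One of these two summands is at least $\fm/2$, so
\[
(1+\fm)^{2N}\one_{\fm>\log L}\lesssim\fn^{2N}\one_{2\fn>\log L}+L^{-N/2}\fm_\BB^{2N}\;.
\]
As $\fn$ is independent of $V(x)$, we get $\|(1+\fm)^N\one_{\fm>\log L}V(x)\|_2\lesssim L^{-N/4}$. By \eqref{eq:Yrho}, the contribution of $Y_{\rho_0}$ is $O(L^{3p-N/4})=O(L^{-1})$. This proves \eqref{eq:atom}.
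\end{proof}

We now fix $N=100p^2$ and write $\CB=\CB_N$ and $\CK=\CK_N$. Let $\Lambda$ bound the norms on $\CB$ of $\Pi$ and of the operators $V\mapsto\zeta(V)\CP_1X^\e(0)$, $\e\in(0,1]$. We fix $L$ so large that Theorem~\ref{thm:contraction} applies to both $N$ and $N+1$, and that
\begin{equation}\label{eq:L}
(2+\Lambda)L^{-1/9}\le1/10\;.
\end{equation}
From here on, constants may depend on $L$.

\begin{corollary}\label{cor:cone}
Let $U,\bar U\in\CK$ with $\|U\|_2,\|\bar U\|_2\le r_0$. Put $H=U-\bar U$ and $H'=\CR U-\CR\bar U$. Consider the cone $\mathcal C=\{V\in\CB:\|V-\Pi V\|_\CB\le\|\Pi V\|_\CB\}$.
\begin{enumerate}
\item If $H\in\mathcal C$, then $H'\in\mathcal C$ and $\|\Pi H'-\Pi H\|_\CB\le\frac15\|\Pi H\|_\CB$.
\item If $H\notin\mathcal C$, then $\|H'-\Pi H'\|_\CB\le\frac15\|H-\Pi H\|_\CB$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply $\Pi$ and $1-\Pi$ to $H'-\Pi H$. By Theorem~\ref{thm:contraction} and \eqref{eq:L}, both $\|\Pi H'-\Pi H\|_\CB$ and $\|H'-\Pi H'\|_\CB$ are at most $\frac1{10}(\|\Pi H\|_\CB+\|H-\Pi H\|_\CB)$.
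\end{proof}

\subsection{Flow of the running coupling}

Fix $\sigma\in(L^{-1},1]$ and a mollifier $\chi$. The \emph{trajectory} with bare coupling $Z$ is the sequence
\[
\e_k=\sigma L^{-k}\;,\qquad U_k=U^{\e_k}=\CR^kU_0\;,\qquad Z_k=\zeta(U_k)\;,\qquad k\ge0\;.
\]
Every $\e\in(0,1]$ equals $\sigma L^{-K}$ for a unique pair $(\sigma,K)$, and then $Z_k=Z^\e(L^{2(k-K)})$ by \eqref{eq:scaling}. All bounds below are uniform in $\sigma$ and $\chi$.

Let $\CQ_j$ be the closed subspace of odd elements of $\CB_{N+1}$ which lie in the sum of the Wiener chaoses of orders $j,j-2,\dots$. By \eqref{eq:equiv} and hypercontractivity, its norm is equivalent to $[\,\cdot\,]_{q,N+1}$ for every $q\in[2,\infty)$. A \emph{formal series} is a sum $V=\sum_{j\ge1}V_j$, where $V_j\colon\End(E)\to\CQ_j$ is a homogeneous polynomial of degree $j$. We write $V_{\le m}$ for its truncation at degree $m$.

The Picard expansion of \eqref{eq:A} with datum $a$ is defined by $a_1(t)=\CP_ta$ and, for $j\ge2$, by $a_j(0)=0$ and
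\begin{equation}\label{eq:picard}
(\partial_t-\Delta)a_j=\sum_{j_1+j_2=j}B(a_{j_1},Da_{j_2})+\sum_{j_1+j_2+j_3=j}P(a_{j_1},a_{j_2},a_{j_3})\;.
\end{equation}
Evaluating at time $T$ and rescaling gives the formal Taylor series $\hat\CR=\sum_j\CR_j$ of $\CR$, with $\CR_1=\CL$. By \eqref{eq:algebra} and induction, a stationary datum $a=U(\cdot)$ satisfies
\[
[a_j(t,0)]_{q,N+1}+\sqrt t\,[Da_j(t,0)]_{q,N+1}\lesssim_{j,q}[U]^j_{jq,N+1}\qquad\text{for }t\le T\;,
\]
and the same holds for the associated multilinear maps. Hence $\CR_j$ is bounded from $\CQ_{i_1}\times\dots\times\CQ_{i_j}$ to $\CQ_{i_1+\dots+i_j}$, and $\hat\CR\circ V$ is a formal series whenever $V$ is.

We say that a family $(U(Z))_{|Z|\le1}$ \emph{has expansion} $V$ if $U(Z)-V_{\le m}(Z)=O(|Z|^{m+1})$ for every $m$, both in $\CB$ and in every $L^q(\PP)$, $q<\infty$.

\begin{lemma}\label{lem:expansion}
\leavevmode
\begin{enumerate}
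\item Every finite formal series $V$ is the expansion of a family $\tilde V(Z)\in\CK$.
\item If $U(Z)\in\CK$ has expansion $V$, then $\CR U(Z)$ has expansion $\hat\CR\circ V$.
\item For $\e\in(0,1]$, the family $U^\e$ has expansion $\sum_ja_j(1,0)$, where $a=ZX^\e$.
\end{enumerate}
The error bounds in \textup{(a)} and \textup{(b)} depend only on bounds for the input. Those in \textup{(c)} are uniform for $\e$ bounded away from $0$.
\end{lemma}

\begin{proof}
Every variable $Y$ in the statement satisfies $\|Y-\E_RY\|_4\lesssim R^{-N-1}$. For $\CR U$ this follows from \eqref{eq:difference}, \eqref{eq:arho} and Proposition~\ref{prop:Gamma}(a). So it suffices to prove the bounds in $L^q(\PP)$. Indeed, the bound in $\CB$ at order $m$ then follows from \eqref{eq:interp} applied to the remainder at order $(m+1)(N+1)$.

(a) Define
\[
\tilde V(Z)=\sum_{R\in\DD}d_RV(Z)\,\one\{|d_RV(Z)|\le\tfrac12R^{-N-1}\}\;.
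\]
This belongs to $\CK$. We have $\|d_RV(Z)\|_q\lesssim_q|Z|R^{-N-1}$ for all $q$. By the inequalities of Markov and H\"older, $\|V(Z)-\tilde V(Z)\|_q$ is smaller than any power of $|Z|$.

(b) Let $A=\CS U(\cdot)$ with $|U|\le M$. Iterate Duhamel's formula, using \eqref{eq:stat2} and H\"older's inequality. For every $m$ and $q$ this gives $q'<\infty$ such that
\[
\Big\|\Big(A-\sum_{j\le m}a_j\Big)^\sharp_t(0)\Big\|_q\lesssim\|U\|_{q'}^{m+1}\qquad\text{for }t\le T\;.
\]
It remains to substitute the expansion of $U$ into the polynomials $a_j$.

(c) Let $\tilde a=a\one_{|a|\le1}$. The supremum of $|X^\e|$ over a unit ball has moments of all orders. So the probability that $a$ and $\tilde a$ differ somewhere on $\BB_{1/|Z|}$ is smaller than any power of $|Z|$. By Lemma~\ref{lem:local} and \eqref{eq:apriori}, so is $\|U^\e-\CS_1\tilde a(0)\|_q$. Now argue as in (b) with the bounded datum $\tilde a$.
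\end{proof}

Let $\hat U_k$ be the expansion of $U_k$ and let $\hat Z_k=\zeta\circ\hat U_k$. Since $\zeta$ vanishes on even chaoses, $\hat Z_k$ has only terms of odd degree. Its linear term is $Z$, so it is formally invertible. We change variables from the bare to the running coupling by setting
\[
V^k=\hat U_k\circ\hat Z_k^{-1}\;,\qquad\Phi^k=\hat Z_{k+1}\circ\hat Z_k^{-1}=\mathrm{id}+\Phi^k_3+\Phi^k_5+\cdots\;.
\]
Then $V_1^k(Z)=Z\CP_1X^{\e_k}(0)$, and
\begin{equation}\label{eq:conj}
\zeta\circ V^k=\mathrm{id}\;,\qquad V^{k+1}\circ\Phi^k=\hat\CR\circ V^k\;.
\end{equation}

\begin{lemma}\label{lem:formal}
For each $j$ there exist $V_j$ and $\Phi_j$, independent of $\sigma$ and $\chi$, such that $V^k_j=V_j+O(2^{-k})$ and $\Phi^k_j=\Phi_j+O(2^{-k})$. Moreover $V_1(Z)=Z\Psi$ and $\Phi_3=\log(L^2)\,\beta$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:contraction}, $\CL$ has norm at most $\frac1{10}$ on $\CQ_j\cap\ker\zeta$. The case $j=1$ follows from $V^k_1(Z)-Z\Psi=\CL^k(V_1^0(Z)-Z\Psi)$.

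For $j\ge2$, the polynomial $V^k_j$ takes values in $\ker\zeta$. Applying $\zeta$ to the terms of degree $j$ in \eqref{eq:conj} shows that $\Phi^k_j$ is a fixed continuous polynomial function of $(V^k_i)_{i<j}$. Hence \eqref{eq:conj} takes the form $V_j^{k+1}=\CL V_j^k+G_j^k$, where $G^k_j$ is a fixed continuous polynomial function of $(V_i^k,V_i^{k+1})_{i<j}$. By induction $G_j^k=G_j+O(2^{-k})$. So $V_j^k$ converges to $\sum_{i\ge0}\CL^iG_j$ at the same rate.

To identify $\Phi_3$, let $a_j$ be given by \eqref{eq:picard} with $a=Z\,\chi*X$, and put $c_j(t)=\zeta(a_j(t,0))$. By scaling,
\begin{equation}\label{eq:cj}
\hat Z_k=\sum_jc_j(\e_k^{-2})\;,\qquad\text{so that}\qquad\Phi_3^k=c_3(L^2\e_k^{-2})-c_3(\e_k^{-2})\;.
\end{equation}
On polynomials $Y$ in $X$ we have $\zeta(Y)e=\E\,\partial_eY$, where $\partial_e$ is the derivative under the shift of $X$ by the constant $e$. From \eqref{eq:picard}, $\partial_ea_1=Ze$ and $\partial_ea_2(t)=tB(Ze,Da_1(t))$. Spatial derivatives of stationary fields have mean zero, so
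\[
c_3'(t)e=\E\Big[3P(a_1,a_1,Ze)+tB\big(B(Ze,Da_1),Da_1\big)+tB\big(a_1,DB(Ze,Da_1)\big)\Big]\;.
\]
Let $\psi$ be one component of $\CP_t\chi*X$. A computation in Fourier space gives, as $t\to\infty$,
\[
t\,\E\psi^2\to\varsigma\;,\qquad t^2\,\E[\partial_i\psi\,\partial_j\psi]=-t^2\,\E[\psi\,\partial_i\partial_j\psi]\to\frac{\varsigma}{2n}\delta_{ij}\;.
\]
Hence $tc_3'(t)\to\beta(Z)$, and \eqref{eq:cj} gives $\Phi_3=\log(L^2)\beta$.
\end{proof}

\begin{proposition}\label{prop:flow}
There exists $r>0$ with the following property. If $|Z|,|Z_0|,\dots,|Z_k|\le r$, then $Z_0=Z+O(|Z|^3)$, $\|U_k\|_2\le r_0$, and, uniformly in $k$,
\begin{gather}
\|U_k-V^k_{\le5}(Z_k)\|_\CB\lesssim|Z_k|^6\;,\label{eq:slave}\\
Z_{k+1}=Z_k+\log(L^2)\beta(Z_k)+\Phi_5(Z_k)+O(2^{-k}|Z_k|^3+|Z_k|^6)\;,\label{eq:flow}\\
\|A^{\e_k}_t(0)-Z_k\CP_tX^{\e_k}(0)\|_2\lesssim|Z_k|^2\qquad\text{for }t\in[1,L^2]\;.\label{eq:between}
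\end{gather}
\end{proposition}

\begin{proof}
Let $\epsilon^{(k)}$ be the left-hand side of \eqref{eq:slave}. Lemma~\ref{lem:expansion}(c) and $\hat U_0=V^0\circ\hat Z_0$ give $Z_0=Z+O(|Z|^3)$ and $\epsilon^{(0)}\lesssim|Z_0|^6$. We prove by induction that $\epsilon^{(k)}\le C_*|Z_k|^6$, where $C_*$ is chosen large and then $r$ small. The constants $C$ below depend on neither $C_*$ nor $k$.

Suppose that the bound holds at step $k$. Apply Lemma~\ref{lem:expansion}(a) to $V^k_{\le5}$, and let $\tilde U\in\CK$ be the value of the resulting family at $Z_k$. Then
\[
\|U_k-\tilde U\|_\CB\le\epsilon^{(k)}+C|Z_k|^6\;,\qquad|\zeta(U_k-\tilde U)|\le C|Z_k|^6\;.
\]
For small $r$, both $U_k$ and $\tilde U$ have $L^2$-norm at most $r_0$. Put $Z'=\Phi^k_{\le5}(Z_k)$. By Lemma~\ref{lem:expansion}(b) and \eqref{eq:conj}, $\CR\tilde U=V^{k+1}_{\le5}(Z')+O(|Z_k|^6)$ in $\CB$. This is uniform in $k$ by Lemma~\ref{lem:formal}. Theorem~\ref{thm:contraction} now gives
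\[
U_{k+1}=V^{k+1}_{\le5}(Z')+Y\;,\qquad\|Y\|_\CB\le L^{-1/9}\epsilon^{(k)}+C|Z_k|^6\;.
\]
Applying $\zeta$ yields $Z_{k+1}=Z'+\zeta(Y)$, which is \eqref{eq:flow}. For small $r$ it follows that $|Z_k|^6\le2|Z_{k+1}|^6$, and that $\|V^{k+1}_{\le5}(Z_{k+1})-V^{k+1}_{\le5}(Z')\|_\CB\le(1+\Lambda)\|Y\|_\CB$. By \eqref{eq:L},
\[
\epsilon^{(k+1)}\le(2+\Lambda)\|Y\|_\CB\le(C_*/5+C)\,|Z_{k+1}|^6\;.
\]
This closes the induction if $C_*$ is large.

Finally, $\|U_k-\tilde U\|_4^2\le2M\|U_k-\tilde U\|_2$, so $\|U_k\|_4\lesssim|Z_k|$. Duhamel's formula from time $1$ and \eqref{eq:stat2} give $\|A^{\e_k}_t(0)-(\CP_{t-1}U_k(\cdot))(0)\|_2\lesssim|Z_k|^2$. Together with \eqref{eq:slave}, this proves \eqref{eq:between}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $L$ and $r$ as above and $\kappa=\log2/\log(L^2)$. Part (a) is Proposition~\ref{prop:flow}, rescaled by \eqref{eq:scaling}.

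For (b), let $K$ be the largest integer with $L^{-K}\ge\e\vee\bar\e$. For $0\le k\le K$ put $t_k=L^{2(k-K)}$ and $H_k=U^{\e/\sqrt{t_k}}-\bar U^{\bar\e/\sqrt{t_k}}$. By Proposition~\ref{prop:flow}, Corollary~\ref{cor:cone} applies at every step. There are two cases.

If $H_k\notin\mathcal C$, then $H_j\notin\mathcal C$ for all $j\le k$. Since $\CK$ is bounded in $\CB$,
\[
\|H_k\|_\CB\le2\|H_k-\Pi H_k\|_\CB\lesssim5^{-k}\lesssim\big((\e\vee\bar\e)^2/t_k\big)^\kappa\;.
\]
If $H_k\in\mathcal C$, then $H_j\in\mathcal C$ for all $j\ge k$, and
\[
\|H_k\|_\CB\le2\|\Pi H_k\|_\CB\le2(5/4)^{K-k}\|\Pi H_K\|_\CB\lesssim t_k^{-\kappa}|Z^\e(1)-\bar Z^{\bar\e}(1)|\;.
\]
This proves \eqref{eq:main} at the times $t_k$. Intermediate times follow from \eqref{eq:stat1}, and times $t<t_0$ from \eqref{eq:apriori}.

For (c), suppose that $Z^\e(1)$ converges. By \eqref{eq:main} and \eqref{eq:stat1}, $A^\e_t(x)$ is Cauchy in $L^2(\PP)$, uniformly in $x$ and locally uniformly in $t>0$, and its limit depends only on $\lim Z^\e(1)$. All derivatives of $A^\e$ obey deterministic bounds by \eqref{eq:apriori}, so interpolation gives convergence in the stated sense. Conversely, by \eqref{eq:interp}, convergence of $A^\e_1(0)$ to $A_1(0)$ in $L^2(\PP)$ implies $Z^\e(1)\to\zeta(A_1(0))$.
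\end{proof}

If $Z_\star$ is invariant and $Z=gZ_\star$ with $g>0$, we write $Z_k=g_kZ_\star$. As long as the couplings are small, Proposition~\ref{prop:flow} shows that $g_k>0$ and
\begin{equation}\label{eq:inverse}
g_0^{-2}=g^{-2}+O(1)\;,\qquad g_{k+1}^{-2}=g_k^{-2}-2b\log(L^2)+O(2^{-k}+g_k^2)\;.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:trivial}]
If $B=0$ and $\xi$ is a standard Gaussian vector in $E$, then Wick's formula gives
\[
\langle\beta(Z),Z\rangle=\varsigma\,\E\langle P(Z\xi),Z\xi\rangle\le-c\varsigma|Z|^4\;.
\]
In general, the hypothesis and homogeneity give $-\langle\beta(Z),Z\rangle\asymp|Z|^4$. Put $y_k=|Z_k|^{-2}$. By \eqref{eq:flow}, there are $r'\in(0,r]$ and $c'>0$ such that
\[
c'-C2^{-k}\le y_{k+1}-y_k\le C
\]
as long as the couplings stay below $r'$. If $Z$ is small, they therefore do so forever, and $y_k\asymp y_0+k$. Thus $|Z_k|\asymp k^{-1/2}$ and $|Z_{k+1}-Z_k|\lesssim k^{-3/2}$ as $k\to\infty$.

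Let $\e=\sigma L^{-K}$, and let $j\in\mathbb Z$ be such that $t\in[L^{2j},L^{2j+2}]$. Then $Z^\e(1)=Z_K$, and the first claim follows from \eqref{eq:between} at step $K+j$. On an invariant line with $b<0$ the same argument applies, and \eqref{eq:inverse} gives $g_K^{-2}\sim2|b|K\log(L^2)\sim4|b\log\e|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AF}]
Let $\e=\sigma L^{-K}$. By \eqref{eq:inverse}, there is $r'\in(0,r/|Z_\star|]$ such that $\max\{g,g_0,\dots,g_K\}\le r'$ implies
\begin{equation}\label{eq:back}
g_{K-j}^{-2}\ge g_K^{-2}+jb\log(L^2)-C\quad(0\le j\le K)\;,\qquad g^{-2}\ge g_K^{-2}-C\;.
\end{equation}
Each $g_k$ is a continuous function of $g$, by Lemmas~\ref{lem:linear} and~\ref{lem:local} and by \eqref{eq:interp}. Let $g'$ be the least $g>0$ for which the above maximum equals $r'$. For $g=g'$, \eqref{eq:back} gives $g_K\ge((r')^{-2}+C)^{-1/2}$, and this bound does not depend on $\e$. If $\bar g$ is below it, there is $g_\e\in(0,g']$ with $g_K=\bar g$. The triple $(g_\e Z_\star,\e,\chi)$ is admissible.

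By Theorem~\ref{thm:main}(c), the solutions converge to a limit $A$ that does not depend on $\chi$ and determines $\bar g$. The variable $A_1(0)$ is bounded. It is not constant, because $\zeta(A_1(0))=\bar gZ_\star\ne0$. So it is not Gaussian.

For small $\bar g$, \eqref{eq:back} gives $g_{K-j}^2\lesssim(1+j)^{-1}$. Inserting this in \eqref{eq:inverse}, we get
\begin{equation}\label{eq:AFrun}
g_{K-j}^{-2}=\bar g^{-2}+2jb\log(L^2)+O(\log(2+j))\;.
\end{equation}
The case $j=K$ gives the asymptotics of $g_\e$. For $t\in[L^{-2j},L^{-2j+2}]$ with $1\le j\le K$, the bounds \eqref{eq:between} and \eqref{eq:interp} give $Z^\e(t)=g_{K-j}Z_\star+O(g_{K-j}^{3/2})$. By \eqref{eq:AFrun}, $\sqrt{2b|\log t|}\,Z^\e(t)\to Z_\star$ as $t\downarrow0$, uniformly in $\e\le\sqrt t/L$. The last claim follows from \eqref{eq:far} on letting first $\e\downarrow0$ and then $t\downarrow0$.
\end{proof}

We turn to the system \eqref{eq:example}. Since $2u\,v\cdot\nabla u\le|\nabla u|^2+u^2|v|^2$, Assumption~\ref{ass} holds with $c=\frac12\min\{\lambda,1\}$. For $Z=gZ_\star$, the solution depends only on the first component of $X$, and $v$ is unchanged under $X\mapsto-X$. Hence $Z_\star$ is invariant.

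Let $e_0,e_1,\dots,e_n$ be the standard basis of $\R\times\R^n$. Then $B_i(e_0,e_0)=e_i$, $B_i(e_i,e_0)=e_0$ and $B_i(e_0,e_i)=0$. So \eqref{eq:beta} gives $b=\varsigma(\frac12-3\lambda)$. We write $\Phi_5(gZ_\star)=b'\log(L^2)\,g^5Z_\star$.

\begin{lemma}\label{lem:twoloop}
If $\lambda=\frac16$ and $\mu$ is sufficiently large, then $b'<0$.
\end{lemma}

\begin{proof}
Identify $\R Z_\star$ with $\R$, and take $Z=Z_\star$ in \eqref{eq:cj}. With $t_k=\e_k^{-2}$, the identity $\hat Z_{k+1}=\Phi^k\circ\hat Z_k$ reads
\[
c_3(t_{k+1})-c_3(t_k)=\Phi_3^k\;,\qquad c_5(t_{k+1})-c_5(t_k)=\Phi_5^k+3\Phi_3^k\,c_3(t_k)\;.
\]
As $b=0$, we have $\Phi_3^k=O(2^{-k})$. This is uniform in $\sigma$, so $b'=\lim_{t\to\infty}c_5(t)/\log t$. This formula does not involve $L$, so we may use it to compare different values of $\mu$.

The Picard expansion has the form $u=u_1+u_3+\cdots$ and $v=v_2+v_4+\cdots$. The parameter $\mu$ first appears in $u_5$, through the source $-\mu|v_2|^2u_1$. Under a unit shift of $X$, the derivatives of $u_1$ and $v_2$ are $1$ and $t\nabla u_1$. So $c_5'(t)$ is affine in $\mu$, with slope $-m(t)$, where
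\[
m(t)=\E|v_2|^2+2t\,\E[u_1\nabla u_1\cdot v_2]\;.
\]
Let $f=u_1\nabla u_1$, so that $v_2(t)=\int_0^t\CP_{t-s}f_s\dd s$. Let $\nu(\mathrm d\xi)=(2\pi)^{-n}|\hat\chi(\xi)|^2|\xi|^{2-n}\dd\xi$. By Wick's formula,
\[
\E[f_t\cdot\CP_{t-s}f_s]=\frac12\iint|\xi+\xi'|^2\,\mathrm e^{-(t-s)|\xi+\xi'|^2-(t+s)(|\xi|^2+|\xi'|^2)}\,\nu(\mathrm d\xi)\,\nu(\mathrm d\xi')\;.
\]
Restricting to $|\xi|,|\xi'|\le t^{-1/2}$ shows that this is at least a multiple of $t^{-3}$ for large $t$, uniformly in $s\le t$. Hence $m(t)\ge c''/t$ for large $t$, with $c''>0$ independent of $\mu$. It follows that $b'(\mu)\le b'(1)-c''(\mu-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Fix $\mu$ as in Lemma~\ref{lem:twoloop}. All constants, including $L$, can be chosen uniformly in $\lambda\in[\frac1{12},\frac16]$. The coefficient $b'$ is continuous in $\lambda$, being a uniform limit of polynomials. So $b'\log(L^2)\le-\theta_0$ for some $\theta_0>0$ and all $\lambda$ near $\frac16$. Put $\theta=b\log(L^2)$, which is positive for $\lambda<\frac16$. By \eqref{eq:flow},
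\begin{equation}\label{eq:BZ}
g_{k+1}=g_k+\theta g_k^3+b'\log(L^2)\,g_k^5+O(2^{-k}g_k^3+g_k^6)\;.
\end{equation}

\medskip\noindent\emph{Step 1: trapping the coupling.} Choose $\gamma_1\in(0,r]$ small, then $\lambda$ so close to $\frac16$ that $0<\theta\le\theta_0\gamma_1^2/32$, then $\gamma_2\in(0,\gamma_1/2]$ small, and finally $k_1$ large. By \eqref{eq:BZ}, as long as the couplings stay below $\gamma_1$, we have $g_{k+1}/g_k\in[\frac12,2]$ and, for $k\ge k_1$,
\[
g_{k+1}<g_k\quad\text{if }g_k\ge\gamma_1/2\;,\qquad g_{k+1}\ge g_k+\tfrac12\theta g_k^3\quad\text{if }g_k\le2\gamma_2\;.
\]
Choose $\hat g\le\gamma_2$ so small that $g\le\hat g$ implies $g_k<\gamma_2$ for $k\le k_1+2$. Every trajectory with $0<g\le\hat g$ then stays in $(0,\gamma_1]$ forever. It first reaches $[\gamma_2,2\gamma_2]$ at a step $k^*$ with $k_1+2<k^*\lesssim g^{-2}$.

\medskip\noindent\emph{Step 2: ordering the trajectories.} Write $U\succ\bar U$ if $U-\bar U\in\mathcal C$ and $\zeta(U-\bar U)$ is a positive multiple of $Z_\star$. Consider two trajectories as in Step 1, possibly with different $g$, $\sigma$ and $\chi$. By Corollary~\ref{cor:cone}(a), $U_k\succ\bar U_l$ implies $U_{k+1}\succ\bar U_{l+1}$.

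Suppose that $k,l\ge k_1$ and $g_k,\bar g_l\le2\gamma_2$. By \eqref{eq:slave} and Lemma~\ref{lem:formal},
\[
\|(1-\Pi)(U_k-\bar U_l)\|_\CB\lesssim\gamma_2|g_k-\bar g_l|+2^{-k_1}+\gamma_2^6\;.
\]
If $\gamma_2$ was chosen small enough and $k_1$ large enough, it follows that $U_k\succ\bar U_l$ whenever $g_k-\bar g_l\ge\theta\gamma_2^3/128$. By Step 1, each of the last two increments before a trajectory reaches $\gamma_2$ is at least $\theta\gamma_2^3/128$. Therefore
\[
U_{k^*}\succ U_{k^*-1}\qquad\text{and}\qquad U_{k^*}\succ\bar U_{\bar k^*-2}\;.
\]
The first relation shows that $g_k$ increases for $k\ge k^*$, so it has a limit. The second shows that $g_{k^*+j}\ge\bar g_{\bar k^*-2+j}$ for all $j\ge0$. Exchanging the two trajectories, we see that the limit $g_*\in[\gamma_2,\gamma_1]$ is the same for all of them. Keeping the second trajectory fixed, we also see that $g_{k^*+j}\to g_*$ as $j\to\infty$, uniformly in $g$, $\sigma$ and $\chi$.

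\medskip\noindent\emph{Step 3: conclusion.} Let $\e=\sigma L^{-K}$ and $g=g_\e$. Since $g_\e^2|\log\e|\to\infty$, we have $K-k^*\to\infty$. So $Z^\e(1)=g_KZ_\star\to g_*Z_\star$. By Theorem~\ref{thm:main}(c), the solutions converge to a limit $A^*$ that depends on neither $g_\e$ nor $\chi$. It is not Gaussian, for the same reason as in Theorem~\ref{thm:AF}.

Now take $g$ fixed and let $\e\downarrow0$ in \eqref{eq:scaling}. We obtain $\sqrt t\,A^*_t(0)=A^*_1(0)\circ S_{\sqrt t}$ and $Z^\e(t)\to g_*Z_\star$ for every $t>0$. The first identity gives self-similarity. The second, together with \eqref{eq:far}, identifies the initial value.
\end{proof}

\appendix

\section{The free field on the torus}\label{app}

Let $X'$ be the Gaussian field on $\R^n/\mathbb Z^n$ with spatial mean zero and covariance $(-\Delta)^{-(n-2)/2}$. We view it as a stationary periodic field on $\R^n$.

\begin{proposition}
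If the solutions started from $Z_\e X^\e$ converge as $\e\downarrow0$, then so do the solutions started from $Z_\e(X')^\e$.
\end{proposition}

\begin{proof}
On test functions supported in $\BB_{1/8}$, the covariance forms of $X$ and $X'$ are both equivalent to the square of the $H^{-(n-2)/2}$-norm. Writing the fractional power as a time integral of heat kernels shows that the two covariance functions differ by a smooth function on $\BB_{1/2}$. By the Feldman--H\'ajek theorem, the restrictions of $X$ and $X'$ to $\BB_{1/8}$ have equivalent laws.

For either field, let $\hat A^\e$ be the solution whose datum is cut off to $\BB_{1/16}$. For $\e<1/16$, it is a function of the field on $\BB_{1/8}$. By Lemma~\ref{lem:local},
\[
|A^\e_s(0)-\hat A^\e_s(0)|\le\delta_s:=Cs^{-1/2}\mathrm e^{-1/(256\sqrt s)}\;.
\]
For the field $X$, the hypothesis gives $\PP(|\hat A^\e_s(0)-\hat A^{\bar\e}_s(0)|>3\delta_s)\to0$ as $\e,\bar\e\downarrow0$. By equivalence of the laws, the same holds for $X'$. Since the solutions are bounded at time $s$, those driven by $X'$ satisfy, by \eqref{eq:stat1},
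\[
\limsup_{\e,\bar\e\downarrow0}\|A^\e_t(0)-A^{\bar\e}_t(0)\|_2\lesssim(t/s)^C\delta_s\qquad\text{for }0<s\le t\;.
\]
The right-hand side vanishes as $s\downarrow0$. Convergence follows as in the proof of Theorem~\ref{thm:main}(c).
\end{proof}

\end{document}
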